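# Mean curvature flow through cylindrical singularities in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that mean curvature flow through cylindrical singularities is unique in every dimension and codimension. We then show that every closed immersion with $|A|^2<\frac4{3n}|H|^2$ has a canonical flow until extinction, with only cylindrical singularities. As a consequence, for $n\ge4k$, a closed $n$-manifold admits a Euclidean immersion with $|A|^2<\frac1{n-k}|H|^2$ if and only if it bounds a handlebody with handles of index at most $k-1$.

## 1. Introduction

### Previous results

An immersion $F_0:M^n\to\mathbb R^N$ is *quadratically $k$-convex* if $|A|^2<\frac1{n-k}|H|^2$. Andrews and Baker [AB] proved that $|A|^2<c|H|^2$ is preserved by mean curvature flow for $c\le\frac4{3n}$, which covers $n\ge4k$. For $k=1$ they proved convergence to a round point.

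For $k=2$ and $n\ge8$, Lynch and Nguyen [LN1] constructed a flow with surgery. They deduced that $M$ is a sphere or a connected sum of $S^{n-1}$-bundles over $S^1$, and posed the case $k\ge3$ as a problem. For $k\ge3$ there are planarity and convexity estimates up to the first singular time [N, LN2], and homology vanishing theorems [LS, OV]. Chow's canonical neighbourhood theorem under tensorial pinching [Ch] also stops at the first singular time.

For embedded hypersurfaces much more is known. Flow through cylindrical singularities is unique, by Hershkovits–White [HW] and the mean convex neighbourhood theorem. That theorem is due to Choi–Haslhofer–Hershkovits and Choi–Haslhofer–Hershkovits–White [CHH, CHHW] for necks, and to Bamler–Lai [BL] in general. The change of topology is described by Székelyhidi [Sz] and Bamler–Schulze–Wang [BSW].

This uniqueness theory rests on the avoidance principle, which fails in higher codimension. There, Colding and Minicozzi [CM2] showed that ancient flows which are cylindrical at $-\infty$ are hypersurfaces.

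### Results

For $0\le j<n$, a *$j$-cylinder* is a rotation of the multiplicity-one flow $S^{n-j}_{\sqrt{-2(n-j)t}}\times\mathbb R^j$ in $\mathbb R^N$. A singular point is *cylindrical of type $j$* if some tangent flow there is a $j$-cylinder. A Brakke flow *starts from* $M_0$ if it equals the classical solution for a short time.

**Theorem A (uniqueness).** *Let $\mathcal M,\mathcal M'$ be unit-regular integral Brakke flows in $\mathbb R^N\times[0,\infty)$ starting from the same closed embedded submanifold. If all singularities of $\mathcal M$ at times $t\le T$ are cylindrical, then $\mathcal M=\mathcal M'$ for $t\le T$.*

There is no curvature hypothesis, and no hypothesis on the singularities of $\mathcal M'$.

Embeddedness is not preserved in higher codimension, so we need immersed flows. A *cylindrical flow* on an interval $I\ni0$ is a metrizable space $\mathcal M$ with a continuous map $\iota=(F,\mathfrak t):\mathcal M\to\mathbb R^N\times I$ such that:

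- $\mathfrak t$ is proper;
- locally, $\iota$ is a homeomorphism onto the support of a unit-regular integral Brakke flow, in a relatively open subset of $\mathbb R^N\times I$, with only cylindrical singularities;
- near $t=0$, it is the classical flow of a closed immersion $F_0$.

Fix $n\ge2$ and $\frac1n<c\le\frac4{3n}$, and let $J$ be the largest integer with $c(n-J)>1$. For $c=\frac1{n-k}$ we have $J=k-1$.

**Theorem B (canonical flow).** *Two cylindrical flows on $I$ with the same initial immersion are isomorphic. If $|A|^2<c|H|^2$ on $F_0$, then a cylindrical flow from $F_0$ exists on $[0,\infty)$ and becomes empty in finite time. Its singularities have type at most $J$, and the pinching holds at all regular points.*

**Theorem C (classification).** *A closed manifold $M^n$ admits an immersion into some Euclidean space with $|A|^2<c|H|^2$ if and only if it is diffeomorphic to the boundary of a compact $(n+1)$-manifold built from handles of index at most $J$.*

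The case $J=1$ recovers the classification of [LN1]. Among the new cases are the following.

**Corollary D.** *(i) No exotic sphere admits a Euclidean immersion with $|A|^2<\frac4{3n}|H|^2$.*

*(ii) For $n\ge12$, the closed simply connected manifolds admitting a quadratically $3$-convex immersion are exactly $S^n$ and the connected sums of linear $S^{n-2}$-bundles over $S^2$.*

The main external input is the codimension-one classification of ancient flows in the preprint [BL]. Section 3 transfers it to all codimensions and shows that the spacetime track is a $C^1$ manifold. Section 4 replaces avoidance by a weighted blow-up argument, inspired by the work of Bamler and Kleiner on Ricci flow [BK]. Section 6 separates the sheets of a pinched flow at a singular time, using a gradient estimate for the heat equation.

## 2. Conventions and quoted results

A *flow* is an $n$-dimensional unit-regular integral Brakke flow. Unit-regular means that each point of Gaussian density one is *regular*: near it the flow is smooth, properly embedded and of multiplicity one. At a final time regularity is one-sided, and limits are taken on the limiting time interval.

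We identify a flow with its spacetime support $\mathcal M$, whose slices are $M_t$. We set $|H|=\infty$ at singular points, and write $\square=\partial_t-\Delta$. The flow $\mathcal M_{X,r}$ is obtained by moving $X$ to the origin and dilating parabolically by $1/r$.

The Gaussian density ratio $\Theta(X,r)$ includes the usual fixed cutoff for local flows. It is nondecreasing in $r$, and is at least $1$ on the support. The density of a $j$-cylinder increases with $j$ and lies in $(1.4,1.6)$.

We say $\mathcal M$ is *$\delta$-close to a $j$-cylinder at $(X,r)$* if, in $B_{1/\delta}\times[-1/\delta,-\delta]$, the flow $\mathcal M_{X,r}$ is a multiplicity-one graph over one, with $C^{[1/\delta]}$ norm at most $\delta$.

We use the following results.

**(F1) Compactness** [I, W2, SW]. Flows with locally bounded mass subconverge to a flow. Supports converge locally in the Hausdorff sense, and convergence is smooth near regular points of the limit.

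**(F2) Existence** [I, §8; W3, §4; W2, §7; SW]. A finite-mass rectifiable mod 2 cycle in a closed Riemannian manifold is the initial datum of an integral Brakke flow. This flow is unit-regular for $t>0$, and $\mu_t\to\mu_0$ as $t\downarrow0$.

**(F3) Stratification** [W1]. If all singularities are cylindrical of type at most $j$, the singular set has parabolic Hausdorff dimension at most $j$. In particular, the measures of such a flow are determined by its support.

**(F4) Classification** [BL, Theorems 1.2, 1.3, 1.10]. A *model of type $j$* is an ancient flow in an affine $(n+1)$-plane whose blow-down is a $j$-cylinder. Every model is a shrinking cylinder, an ancient oval or a translator, possibly times a Euclidean factor. It is convex and noncollapsed. It is smooth before its extinction time, and has bounded curvature on $\{t\le t_0\}$ for each earlier time $t_0$. Its singularities are cylindrical. A limit of models of type at most $j$ is such a model, a static multiplicity-one plane, or empty.

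**(F5) Rigidity** [CIM, CM1]; see also [BL, §7]. An ancient flow in $\mathbb R^{n+1}$ that is $\delta$-close to a $j$-cylinder at $(0,r)$ for all large $r$ is a model of type $j$. Here $\delta>0$ depends only on $n$ and an entropy bound.

**Lemma 2.1.** *Let $\mathcal N\subset\Pi\times\mathbb R$ be a model of type $j$.*

*(a) $\mathcal N$ is the graph $t=u(x)$ of a continuous concave function on $\Pi$. At regular points $|Du|=1/|H|$ and $\operatorname{rank}D^2u\ge n+1-j$.*

*(b) Models of type at most $j$ with $|H|=1$ at the origin form a compact class under smooth local convergence on $\{t\le0\}$. In particular $|\nabla A|\le C_n|H|^2$.*

*(c) $|A|^2\le\frac1{n-j}|H|^2$.*

*Proof.* (a) The slices sweep out $\Pi$ monotonically. Concavity of $u$ is Hamilton's Harnack inequality; see [BLL, Proposition 3.2]. The rank bound is explicit for a cylinder. Any other model is the product of a strictly convex flow with $\mathbb R^l$ for some $l<j$. On its level sets $D^2u$ is a nonzero multiple of $A$, which has rank $n-l$.

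(b) Rescale so that $\Theta(0,1)=1.1$. A limit is then neither flat nor empty. Its origin has density at most $1.1$, so it is regular. Hence $|H|(0)$ subconverges to a positive number.

(c) By (b), the supremum of $q=|A|^2/|H|^2$ over all models of type at most $j$ is attained. Since $\square q\le2\langle\nabla\log|H|,\nabla q\rangle$, the function $q$ is constant in the past of a maximum point. It therefore equals its value on the asymptotic cylinder. ∎

If the graphs of continuous functions converge locally to the graph of a continuous function, then the functions converge locally uniformly, by the intermediate value theorem. We apply this to arrival times without comment.

## 3. Structure near a cylindrical point

Let $P_r=\overline B_r\times[-r^2,0]$. Define the excess
$$E(X,r)=\inf_\Pi\ \sup\{\operatorname{dist}(x,\Pi):(x,t)\in\mathcal M_{X,r}\cap P_1\}\le1,$$
where $\Pi$ ranges over affine $(n+1)$-planes. The next lemma is a local version, for Brakke flows, of the codimension bound in [CM2].

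**Lemma 3.1.** *There are $\theta\in(0,\frac12)$ and $\delta>0$ such that $E(X,\theta r)\le\frac12E(X,r)$ whenever $\mathcal M$ is $\delta$-close to a cylinder at $(X,r)$.*

*Proof.* It suffices to prove the inequality at $(0,1)$, for large $i$, along a subsequence of any sequence $\mathcal M_i$ converging to a cylinder $\mathcal C$. We may assume that $E_i=E_i(0,1)$ is positive, and we have $E_i\to0$.

Let $\ell_i:\mathbb R^N\to\mathbb R^{N-n-1}$ be affine, with $|\ell_i|$ the distance to an optimal plane. The maps $w_i=\ell_i/E_i$ are caloric on the regular part, and are bounded by $1$ on $\mathcal M_i\cap P_1$. They subconverge, for $t<0$, to a caloric map $v$ on $\mathcal C\cap\operatorname{int}P_1$ with $|v|\le1$.

Write $\mathcal C=\{(y,z,t):|y|^2=-2mt\}$, where $m=n-j$. Decompose $v$ into spherical harmonics of degrees $0$, $1$ and at least $2$:
$$v=v_0(z,t)+v_1(z,t)\cdot y+v_2 .$$
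Both $v_0$ and $v_1$ solve the heat equation on $\mathbb R^j$, and $|v_0|\le1$, $|v_1|\le C|t|^{-1/2}$. The $L^2$ mean $\|v_2\|$ over the sphere satisfies, weakly,
$$(\partial_t-\Delta_z)\|v_2\|\le-\tfrac{m+1}{m|t|}\|v_2\| .$$
So $|t|^{-3/4}\|v_2\|$ is subcaloric.

The functions $v_0$, $v_1$ and $|t|^{-3/4}\|v_2\|$ are bounded in $L^1$. Interior estimates therefore bound $v_0$, $v_1$ and their derivatives near the origin, and give $\|v_2\|\le C|t|^{3/4}$. Estimates on $\mathcal C$ at scale $|t|^{1/2}$ then give $|v_2|\le C|t|^{3/4}$. Thus there is an affine map $a$ with bounded coefficients such that
$$|v-a|\le Cs^{3/2}\quad\text{on }\mathcal C\cap P_s$$
for all small $s$.

We transfer this bound to $\mathcal M_i$ up to time $0$. Fix a unit vector $e$ and a point $x_1\in\overline B_\theta$, and put
$$\psi=\langle w_i-a,e\rangle-C_1\theta^{3/2}-C_1\theta^{-2}\big(|x-x_1|^2+2n(t+\theta^4)\big).$$
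For a suitable $C_1$ and large $i$, this is negative on $\mathcal M_i$ along the parabolic boundary of $B_{2\theta}\times[-\theta^4,0]$. Also $\partial_t\psi=\operatorname{tr}_SD^2\psi$ for every $n$-plane $S$. Brakke's inequality with test function $\psi_+^3$ gives $\psi\le0$ on $\mathcal M_i$ in this region. Taking $x=x_1$ yields
$$|w_i-a|\le C\theta^{3/2}\quad\text{on }\mathcal M_i\cap P_\theta .$$
The plane $\{\ell_i=E_ia\}$ shows that $E_i(0,\theta)\le C\theta^{1/2}E_i$. Choose $\theta$ small. ∎

Suppose an ancient flow of bounded entropy is $\delta$-close to a $j$-cylinder at $(0,r)$ for all large $r$. Then $E(0,r)\le2^{-l}E(0,\theta^{-l}r)\to0$, so for $t\le0$ it lies in an $(n+1)$-plane. It stays there by avoidance of shrinking balls. Hence **(F5) holds in every codimension.**

The scale induction in the next proof follows [BL, §7].

**Proposition 3.2.** *Let $\mathcal M_i\to\mathcal M$, and let $X_i\in\mathcal M_i$ converge to a cylindrical point of $\mathcal M$ of type $j$.*

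*(a) If $r_i\to0$, then $(\mathcal M_i)_{X_i,r_i}$ subconverges to a plane or to a model of type at most $j$. The limit is a model if $r_i|H(X_i)|\ge1$.*

*(b) For large $i$, the point $X_i$ is regular or cylindrical of type at most $j$.*

*(c) If the $X_i$ are regular, then $|H(X_i)|\to\infty$. For $r_i=1/|H(X_i)|$, the origin is a regular point of the limit model.*

*Proof.* (a) A diagonal argument gives $R_i\ge r_i$ such that $(\mathcal M_i)_{X_i,R_i}$ converges to a $j$-cylinder. We prove the first assertion from this hypothesis by induction on $j$. We count a plane as the case $j=-1$, which follows from (F1).

Fix a small $\delta$. Let $s_i$ be the infimum of those $s\in[r_i,R_i]$ for which $\mathcal M_i$ is $\delta$-close to a $j$-cylinder at $X_i$ at all scales in $[s,R_i]$. If $R_i/s_i$ is bounded, then $s_i=r_i$ for large $i$, and we are done.

Otherwise, by (F5), $(\mathcal M_i)_{X_i,s_i}$ subconverges to a model $\mathcal N$ of type $j$. If $s_i/r_i$ is bounded we are again done. If it is not, minimality of $s_i$ shows that $\mathcal N$ is not a $j$-cylinder. By the equality case of the monotonicity formula, its tangent flow at the origin is a plane or a $j'$-cylinder with $j'<j$. Another diagonal argument and the induction hypothesis finish the proof.

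If the limit is a plane, smooth convergence gives $r_i|H(X_i)|\to0$. This proves the second assertion.

(b) Let $\mathcal T_i$ be a tangent flow at $X_i$. By (a) and a diagonal argument, $\mathcal T_i$ subconverges to a plane or to a self-similar model, which is a cylinder of type at most $j$. In the first case $\mathcal T_i$ is a plane for large $i$, by (F1). In the second, $\mathcal T_i$ is close to that cylinder at every scale, so it is a cylinder by (F5).

(c) Let $s_i=\inf\{s:\Theta(X_i,s)>1.1\}>0$. Then $s_i\to0$, since the limit point has density greater than $1.4$. The limit at scale $s_i$ is nonflat, and its origin is regular. Hence $s_i|H(X_i)|$ subconverges to a positive number. ∎

**Proposition 3.3.** *At times interior to its interval, the support of a flow with only cylindrical singularities is an $(n+1)$-dimensional $C^1$ submanifold of $\mathbb R^N\times\mathbb R$. At singular points its tangent plane lies in $\mathbb R^N\times\{0\}$.*

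*Proof.* Fix a singular point $X$.

*Step 1. There is a linear $(n+1)$-plane $\Pi$ containing every model $\lim\mathcal M_{Y_i,s_i}$ with $Y_i\in\mathcal M$, $Y_i\to X$ and $s_i\to0$.*

There are $\eta,r_0>0$ such that the following hold for all $Y\in\mathcal M$ near $X$ and all $r\le r_0$ with $\Theta(Y,r)\ge1.1$.

1. If $\Theta(Y,r/\eta)-\Theta(Y,\eta r)\le\eta$, then $\mathcal M$ is $\delta$-close to a cylinder at $(Y,r)$.
2. The set $\mathcal M_{Y,r}\cap\operatorname{int}P_1$ contains $n+2$ points whose spatial positions span a simplex of volume at least $\eta$.

Indeed, by Proposition 3.2 a sequence of counterexamples would converge to a model through the origin. Such a model satisfies (2) for some $\eta$. In case (1) it is self-similar, hence a cylinder.

Put $r_l=\theta^lr_0$, and consider the indices $l$ with $\Theta(Y,r_l)\ge1.1$. They form an initial segment. By monotonicity, the hypothesis of (1) fails for a bounded number of them. At those we use the trivial bound $E(Y,\theta r)\le\theta^{-1}E(Y,r)$, and at the others Lemma 3.1. This gives $E(Y,r_l)\le C2^{-l}$.

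Let $\Pi_l(Y)$ be the direction of an optimal plane at $(Y,r_l)$. By (2),
$$|\Pi_l(Y)-\Pi_{l-1}(Y)|\le C2^{-l}.$$
So $\Pi_l(X)$ has a limit $\Pi$. For fixed $l$ and $Y$ close enough to $X$, property (2) at $X$ gives $|\Pi_l(Y)-\Pi_l(X)|\le C2^{-l}$. Hence $\Pi_{l_i}(Y_i)\to\Pi$ whenever $Y_i\to X$, $l_i\to\infty$ and $\Theta(Y_i,r_{l_i})\ge1.1$.

If $\mathcal M_{Y_i,s_i}$ converges to a model, we can choose such $l_i$ with $r_{l_i}$ comparable to $s_i$. An open piece of the model then lies in $\Pi$, and so all of it does.

*Step 2. If $X_i\ne Y_i$ in $\mathcal M$ both tend to $X$, every limit of their secant lines lies in $\Pi\times\{0\}$.*

Let $d_i$ be their parabolic distance, and put $s_i=\max\{d_i,1/|H(X_i)|\}$. Then $\mathcal M_{X_i,s_i}$ subconverges to a model, the graph of a function $u$ on $\Pi$. Write $Y_i-X_i=(s_i\xi_i,s_i^2\tau_i)$.

If $d_i/s_i\not\to0$, then $(\xi_i,\tau_i)$ subconverges to some $(\xi,u(\xi))\ne0$, so $\xi\ne0$. If $d_i/s_i\to0$, the flows converge smoothly near the origin. In both cases $|\tau_i|\le C|\xi_i|$, and $\xi_i/|\xi_i|$ approaches $\Pi$. Since $s_i\to0$, the claim follows.

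*Step 3.* We now have, at every $X\in\mathcal M$, an $(n+1)$-plane $T_X$ containing all limits of secants. The tangent cone at $X$ is all of $T_X$; at singular points this holds because the tangent flow sweeps out $\Pi$.

The orthogonal projection $\pi$ to $T_X$ is therefore bi-Lipschitz on a compact neighbourhood $K$ of $X$ in $\mathcal M$. It is also an isomorphism on $T_Y$ for $Y$ near $X$.

Suppose $\pi(K)$ omits a point very close to $\pi(X)$, and let $\pi(Y)$ be a nearest point of $\pi(K)$ to it. Then $\pi(T_Y)$ lies in a half-space, which is impossible. So $\mathcal M$ is a Lipschitz graph near $X$. The secant property says that this graph is strictly differentiable everywhere, hence $C^1$. ∎

## 4. Uniqueness

**Lemma 4.1.** *Let $\mathcal N$ be a model with the origin as a regular point. Let $\mathcal N'$ be a model, a plane or empty. Suppose*
$$\operatorname{dist}(x,N'_t)\le2|H(x,t)|^2\quad\text{for all }(x,t)\in\mathcal N\text{ with }t\le0,\ |H|<\tfrac12. \tag{4.1}$$
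*Then $\mathcal N=\mathcal N'$ for $t\le0$.*

*Proof. Step 1. $\mathcal N'$ is a model in the same plane as $\mathcal N$.*

As $t\to-\infty$, the slice $N_t$ contains an almost cylindrical region of size $|t|^{1/2}$. By (4.1), this region lies within $O(|t|^{-1})$ of $N'_t$. So $\mathcal N'$ is a model, in some plane $\Pi'$.

The convex hulls of these regions exhaust the plane $\Pi$ of $\mathcal N$, and $\operatorname{dist}(\cdot,\Pi')$ is convex. Hence $\Pi=\Pi'$. Let $u,u'$ be the arrival times, and put $w=u'-u$ on $\{u\le0\}$.

*Step 2. If $u(x_i)\le0$ and $h_i=|H(x_i,u(x_i))|\to0$, then $w(x_i)\to0$.*

Rescale both flows by $h_i$ about $(x_i,u(x_i))$. The first subconverges to a model $\mathcal N_\infty$ that is regular at the origin. By (4.1), the limit of the second contains $\mathcal N_\infty\cap\{t\le0\}$. It is therefore also a model that is regular at the origin.

Thus the rescaled functions $u'_i$ have bounded gradient near $0$. By (4.1), $u'_i$ vanishes at a point within $2h_i^3$ of $0$. Scaling back gives $|w(x_i)|\le Ch_i$.

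*Step 3.* Suppose $m=\sup|w|\in(0,\infty]$, and choose $x_i$ with $|w(x_i)|\to m$. The numbers $h_i$ are bounded below by Step 2, and above by (F4).

Translate $(x_i,u(x_i))$ to the origin and pass to a limit. The limit pair satisfies (4.1), so by Step 1 it consists of two models. Hence the arrival times converge locally uniformly, and $m<\infty$. Replacing the pair by its limit, we may assume that $w(0)=a$ with $|a|=m$.

For $t\le0$ consider the convex sets $K_t=\{u\ge t\}$ and $K'_t=\{u'-a\ge t\}$.

- If $a=m$, then $u'-a\le u$ on $\{u\le0\}$, so $K'_t\subset K_t$.
- If $a=-m$, then $\partial K_t\subset K'_t$, so $K_t=\operatorname{conv}\partial K_t\subset K'_t$.

The boundaries touch at the origin at time $0$. The tangent flow of $\partial K'_t$ there lies in a half-space, so it is not a cylinder, and the point is regular. The strong maximum principle now gives $\partial K_t=\partial K'_t$ for all $t\le0$. So $w\equiv a\ne0$, contradicting Step 2.

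Therefore $w\equiv0$. Thus $N_t\subset N'_t$ for $t\le0$, and equality follows from connectedness. ∎

**Proposition 4.2.** *Let $\mathcal M,\mathcal M'$ be compactly supported flows in a flat Riemannian manifold, defined for $t$ near $T$. Suppose they agree for $t<T$, and that all singularities at time $T$ are cylindrical. Then they agree for $t$ near $T$.*

*Proof.* Tangent flows at time $T$ are determined, for negative times, by the past. By Proposition 3.2(b), both flows have only cylindrical singularities for $t$ near $T$.

At regular points $X=(x,t)$ of $\mathcal M$ put
$$\rho=\frac1{1+|H|},\qquad d=\min\Big\{1,\frac{\operatorname{dist}(x,M'_t)}{\rho}\Big\},\qquad\Phi(s)=\sup_{t\le s}\rho^3d\le1 .$$
It suffices to show that $\Phi(s)=0$ for some $s>T$. Regular points are dense, so this gives $\mathcal M\subset\mathcal M'$ up to time $s$, and the argument is symmetric.

Suppose not. Then there are regular points $X_i=(x_i,t_i)$ with $t_i\downarrow T$ such that, writing $\rho_i=\rho(X_i)$ and $d_i=d(X_i)>0$,
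$$\rho^3d\le2\rho_i^3d_i\qquad\text{for }t\le t_i. \tag{4.2}$$
We may assume that $X_i\to X$.

Where one smooth flow is a small normal graph $V$ over another, $V$ solves a homogeneous linear parabolic system. As the two flows converge smoothly to the same limit, this system converges to the Jacobi equation
$$\nabla_tV=\Delta^\perp V+\langle V,A_{ab}\rangle A_{ab}. \tag{4.3}$$

*Case 1: $X$ is regular.* Near $X$, the flow $\mathcal M'$ is such a graph, with $V=0$ for $t\le T$. So $d_i\to0$, and (4.2) gives $|V|\le Cd_i$ near $X$ for $t\le t_i$. Interior estimates give $|\nabla_tV|\le Cd_i$. Hence
$$d_i\le C|V(X_i)|\le Cd_i(t_i-T),$$
which is impossible for large $i$.

*Case 2: $X$ is singular.* By Proposition 3.2, $\rho_i\to0$, and $\mathcal M_{X_i,\rho_i}$ subconverges to a model $\mathcal N$ with $|H|=1$ at the origin. Likewise $\mathcal M'_{X_i,\rho_i}$ subconverges to some $\mathcal N'$ that is a model, a plane or empty.

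In rescaled quantities, (4.2) reads
$$\min\{\tilde\rho^3,\ \tilde\rho^2\operatorname{dist}(x,M'_t)\}\le2d_i\le2,\qquad\tilde\rho=(\rho_i+|H|)^{-1}. \tag{4.4}$$
In the limit this gives (4.1). By Lemma 4.1, $\mathcal N'=\mathcal N$ for $t\le0$.

Both rescaled flows therefore converge smoothly to $\mathcal N$ on $\{t\le0\}$, and $d_i\to0$. Write the second as a normal graph $V_i$ over the first. By (4.4) and interior estimates, $V_i/d_i$ subconverges to a solution of (4.3) on $\mathcal N\cap\{t\le0\}$ with
$$|V|\le2|H|^2,\qquad|V(0)|=1 .$$

The function $q=|V|/|H|$ satisfies $q\le2|H|$, so it is bounded. Choose points at which $q$ tends to its supremum. At these points $|H|$ is bounded above and below. After translating and taking a limit, we may assume that $q$ attains a positive maximum.

Where $V\ne0$ we have $\square|V|\le|A|^2|V|$, while $\square|H|=|A|^2|H|$. By the strong maximum principle, $q$ is constant at all earlier times. This contradicts $q\le2|H|$, because $\inf|H|=0$ there. ∎

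*Proof of Theorem A.* Let $T_0>0$ be the supremum of the times up to which the flows agree. Proposition 4.2 and (F3) exclude $T_0\le T$. ∎

## 5. Immersed flows

Let $\mathcal M$ be a cylindrical flow, and let $\Omega$ be relatively open in spacetime. A *piece over $\Omega$* is an open and closed subset of $\iota^{-1}(\Omega)$. Its pushforward is an integral Brakke flow in $\Omega$, being locally a finite sum of flows. The density of the pushforward at a point is the sum of the densities at the preimages. In particular, a piece whose densities are all less than $2$ is embedded.

**Lemma 5.1.** *A cylindrical flow on $[0,T)$ has at most one extension to $[0,T]$. It has one if each $(x,T)$ has a neighbourhood $\Omega$ with the following property: $\iota^{-1}(\Omega)$ is a finite disjoint union of embedded pieces, and the closure of each in $\Omega\cap\{t\le T\}$ is a flow with only cylindrical singularities.*

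*Proof.* Attach to each piece its limit points at time $T$. We check that these completions agree on overlaps.

Let $Y$ be such a limit point of a piece $\mathcal V$, and let $\{\mathcal V'_b\}$ be another decomposition near $Y$. Each $\mathcal V\cap\mathcal V'_b$ that accumulates at $Y$ contributes at least $1$ to the density of $\mathcal V$ at $Y$. That density is less than $2$, so exactly one of them does. By symmetry, $\mathcal V=\mathcal V'_b$ near $Y$. Hence the completions glue.

Any extension yields such decompositions, since $\iota$ is proper and locally injective. This proves uniqueness. ∎

**Lemma 5.2.** *Let $\mathcal M$ be a cylindrical flow on $[0,T]$. Any two extensions beyond $T$ agree for a short time. An extension exists if all singularities at time $T$ have type at most $n-2$.*

*Proof.* We embed $M_T$ in a flat manifold. Fix a metric $d$ on the compact space $M_T$. Since $F$ is locally injective, there are $\delta,\varepsilon>0$ such that $d(p,q)\le3\delta$ and $|F(p)-F(q)|<2\varepsilon$ imply $d(p,q)<\delta$. Put
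$$U=\{(p,x)\in M_T\times\mathbb R^N:|x-F(p)|<\varepsilon\}/\!\sim,$$
where $(p,x)\sim(q,x)$ if $d(p,q)<\delta$.

By the choice of $\varepsilon$, this is an open and closed equivalence relation on pairs with the same $x$. So $U$ is a flat manifold, $(p,x)\mapsto x$ is a local isometry, and $p\mapsto(p,F(p))$ embeds $M_T$.

On $\mathcal M$, or on any extension, this lift of $F$ extends to nearby times by local inversion. By compactness it stays injective on slices. The flows thus become embedded flows in $U$, and Proposition 4.2 gives uniqueness.

For existence, modify $U$ away from $M_T$ to obtain a closed Riemannian manifold. By (F3), the singular set of $M_T$ is $\mathcal H^{n-1}$-null. The mod 2 boundary of $M_T$ is supported in that set, so it vanishes. Continue the flow by (F2). For a short time it stays in the flat region.

At a regular point of $M_T$, the concatenated flow has density one. It does not vanish suddenly there, because $\mu_t\to\mu_T$. So it is smooth across that point, by Brakke's regularity theorem in its end-time form [ST], applied at a slightly later time. Hence the concatenated flow is unit-regular. By Proposition 3.2(b), its singularities remain cylindrical for a short time. Now project to $\mathbb R^N$. ∎

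*Proof of uniqueness in Theorem B.* An isomorphism is a homeomorphism that commutes with $\iota$ and is the identity at time $0$. Two isomorphisms differ on an open and closed set. This set has no earliest point, since every point at a positive time is a limit of earlier points. So it is empty.

Isomorphisms on different initial intervals are therefore compatible. By Lemmas 5.1 and 5.2, the set of times up to which one exists is closed and open. ∎

## 6. Existence for pinched immersions

Choose $c_0<c$ such that $c_0(n-J)>1$ and $|A|^2<c_0|H|^2$ initially. Let $\mathcal M$ be a cylindrical flow from $F_0$ on $[0,T)$, with singularities of type at most $J$. Put
$$Q=c|H|^2-|A|^2,\qquad Q_0=c_0|H|^2-|A|^2 .$$

### 6.1 Estimates through singularities

Write $A=h\nu+A^-$, where $\nu=H/|H|$ and $A^-\perp\nu$, and let $\mathring h$ be the trace-free part of $h$. By [AB],
$$\square Q=2(|\nabla A|^2-c|\nabla H|^2)+2(c|H|^2|h|^2-R_1),$$
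where
$$R_1\le|h|^4+4|\mathring h|^2|A^-|^2+\tfrac32|A^-|^4,\qquad|\nabla A|^2\ge\tfrac3{n+2}|\nabla H|^2 .$$
Hence
$$c|H|^2|h|^2-R_1\ge|h|^2Q+|A^-|^2\big(\tfrac1n|H|^2-3|\mathring h|^2-\tfrac32|A^-|^2\big).$$
The last bracket is at least $3Q$, because
$$Q+|\mathring h|^2+|A^-|^2=(c-\tfrac1n)|H|^2\le\tfrac1{3n}|H|^2 .$$
So there is $\kappa=\kappa(n)>0$ such that, wherever $Q>0$,
$$\square Q\ge2|A|^2Q+\kappa|\nabla A|^2. \tag{6.1}$$
The same inequality holds for $Q_0$.

**Lemma 6.1.** *On the regular part of $\mathcal M$ we have $Q_0>0$ and $|\nabla A|\le C|H|^2$. The flow is empty after a time depending only on $F_0$.*

*There is also $\sigma>0$ with the following property. If $|H(X)|\le1/r$ and $\mathfrak t(X)\ge r^2$, then the intrinsic backward parabolic neighbourhood of $X$ of radius $\sigma r$ is regular, and on it $|\nabla^lA|\le C_lr^{-l-1}$. The constants do not depend on $T$.*

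*Proof.* By Proposition 3.2(c) and Lemma 2.1, on approaching the singular set we have
$$|H|\to\infty,\qquad\limsup\frac{|A|^2}{|H|^2}\le\frac1{n-J}<c_0,\qquad\limsup\frac{|\nabla A|}{|H|^2}\le C_n .$$
In particular $Q_0\to\infty$ there. The maximum principle therefore applies on the regular part, and gives $Q_0>0$. It follows that $Q$, $|A|^2$ and $|H|^2$ are uniformly comparable. The inequality $\square Q\ge\frac2{nc}Q^2$ bounds the extinction time.

For the gradient estimate we use the computation of [LN1, Theorem 4.1]. Combining (6.1) with $\square|\nabla A|^2\le-2|\nabla^2A|^2+C|A|^2|\nabla A|^2$ shows that $f=|\nabla A|^2/Q^2$ satisfies
$$\square f\le Qf\,(C-\kappa f)+2\langle\nabla\log Q,\nabla f\rangle .$$
The function $f$ is bounded initially, and its upper limit at the singular set is at most $C_n^2(c-c_0)^{-2}$. So $f\le C$.

For the last statement, scale to $r=1$. Follow the trajectory of $X$ backwards for time at most $\sigma^2$, and only while $|H|\le2$ on it.

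The function $1/|H|$ is uniformly Lipschitz on the regular part of each slice, and tends to zero at the singular set. So intrinsic balls of a fixed radius about the trajectory are regular, with $|A|+|\nabla A|\le C$. The trajectory and its tangent plane move with bounded speed. For small $\sigma$, these balls therefore contain graphs $\varphi(\cdot,t)$ over a fixed disc, with $\|\varphi\|_{C^3}\le C$.

The equation $\partial_t\varphi=g^{ab}(D\varphi)\partial_{ab}\varphi$ gives $\|\partial_t\varphi\|_{C^1}\le C$. By interpolation,
$$|D^2\varphi(t)-D^2\varphi(t')|\le C|t-t'|^{1/2}.$$
So for small $\sigma$, the value $|H|=2$ is never reached. Interior estimates give the higher derivatives. ∎

### 6.2 Blow-up at the final time

Suppose $T<\infty$. Fix $x_0\in\mathbb R^N$, and let $\mathcal M_i$ be the rescalings of $\mathcal M$ about $(x_0,T)$ at scales $r_i\to0$.

**Lemma 6.2.** *Along a subsequence, the time $-1$ slices of $\mathcal M_i$ converge locally smoothly, as proper immersions, to a finite disjoint union of planes and cylinders of type at most $J$. Their images may intersect or coincide.*

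*Proof.* Apply Huisken's monotonicity formula to the pushforward. On compact subsets of $\{t<0\}$ it gives
$$\iint\Big|H-\frac{x^\perp}{2t}\Big|^2\to0,\qquad\iint|H|^2\le C .$$

Fix $L$, and work over $B_L\times(-2,-\frac12)$. Consider a sequence of points with bounded $|H|$. By Lemma 6.1, the flows subconverge smoothly on backward neighbourhoods of these points. The limit satisfies $H=x^\perp/2t$, so $|H|\le L+o(1)$ along the sequence.

For large $i$, the set $\{|H|>L+1\}$, including the singular points, is therefore a piece on which $\inf|H|\to\infty$. Its spacetime mass tends to zero. By monotonicity, it eventually has no point over $B_{L-1}\times(-\frac32,-\frac12)$.

The slices thus subconverge smoothly to a properly immersed shrinker of finite entropy. It has finitely many components, since each has Gaussian area at least $1$. On a component $\Sigma$ we have $|\nabla H|\le C|H|^2$ and $|A|^2\le c_0|H|^2$. So either $\Sigma$ is a plane, or $H$ never vanishes.

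In the second case put $w=\sqrt Q$ and $\mathcal L=\Delta-\frac12x^\top\cdot\nabla$. On the self-similar flow at time $-1$, the operator $\square$ acts on $w$ and on $|H|$ as $\frac12-\mathcal L$. From $\square|H|\le|h|^2|H|$ and (6.1) we get
$$w\,\mathcal L|H|-|H|\,\mathcal Lw\ \ge\ |H|\Big(|A^-|^2w+\frac\kappa{2w}|\nabla A|^2\Big).$$
Integrate against $e^{-|x|^2/4}$. The left side integrates to zero, because
$$w\,\big|\nabla|H|\big|+|H||\nabla w|\le C|H|^3\le C|x|^3 .$$
So $A^-=0$ and $\nabla A=0$. Then $\nu$ is parallel, and $\Sigma$ is a hypersurface of an $(n+1)$-plane with parallel second fundamental form.

Hence $\Sigma$ covers a cylinder $S^{n-j}\times\mathbb R^j$. The pinching forces $j\le J$. Since $n-J\ge2$, the covering is trivial. ∎

### 6.3 Separation of sheets

Two nearly coincident sheets could in principle be joined by a distant fold that moves in arbitrarily fast, as a thin grim reaper does. The next lemma excludes this.

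**Lemma 6.3.** *For each $R\ge1$ there is $L\ge2R$ with the following property. Suppose the time $-1$ slice of $\mathcal M_i$ over $B_L$ is regular, and let $S$ be an open and closed subset of it. Then there is a piece over $B_R\times[-1,0)$ whose time $-1$ slice is $S\cap F^{-1}(B_R)$.*

*Proof.* Let $\zeta$ be a cutoff supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. Solve $\square\chi=0$ on the regular part for $t\in[-1,0)$, with initial value $\zeta(|x|/L)$ on $S$ and $0$ elsewhere. Exhaustion by Dirichlet problems gives a solution with $0\le\chi\le1$. By Lemma 6.1 and interior estimates, $|\nabla\chi|\le C|H|$ near the singular set.

*Step 1: a gradient estimate.* Bochner's formula and the Gauss equation give
$$\square|\nabla\chi|^2=-2|\nabla^2\chi|^2+2|A(\nabla\chi,\cdot)|^2 .$$
In any orthonormal frame,
$$|A(e_1,\cdot)|^2\le|A|^2-\sum_{a\ge2}|A_{aa}|^2\le|A|^2-\frac{(|H|-|A|)^2}{n-1}\le\beta|A|^2$$
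for some $\beta\in(0,1)$, because $c<1$. Hence, where $\nabla\chi\neq0$,
$$\square|\nabla\chi|\le\beta|A|^2|\nabla\chi| .$$

Choose $K$ with $2|A|^2\le KQ$, and put $Z=e^{K(t+1)}(1+Q)$. By (6.1), $\square Z\ge2|A|^2Z$. So both $Z$ and $Z^{\beta/2}$ are supersolutions of $\square-\beta|A|^2$.

Initially $|\nabla\chi|\le C/L$, and $|\nabla\chi|/Z\to0$ at the singular set. The maximum principle gives $|\nabla\chi|\le CL^{-1}Z^{\beta/2}+\eta Z$ for every $\eta>0$. Therefore
$$|\nabla\chi|^2\le CL^{-2}(1+Q)^\beta, \tag{6.2}$$
with $C$ independent of $L$ and $i$.

*Step 2: $\chi$ stays near $0$ or $1$.* Put
$$\Psi=t+2-(1+Q)^{\beta-1}\in[0,2].$$
This is an increasing concave function of $Q$, so
$$\square\Psi\ge1+2(1-\beta)(1+Q)^{\beta-2}|A|^2Q\ge C^{-1}(1+Q)^\beta .$$
We also have $\square\big(\chi(1-\chi)\big)=2|\nabla\chi|^2$, and initially $\chi(1-\chi)\le|x|^2/L^2$. By (6.2) and the maximum principle,
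$$\chi(1-\chi)\le L^{-2}\big(C\Psi+|x|^2+2n(t+1)\big)+\eta Q$$
for every $\eta>0$. The term $\eta Q$ takes care of the singular set. Let $\eta\to0$ and take $L$ large. Then $\chi(1-\chi)<\frac14$, and so $\chi\ne\frac12$, over $B_R\times[-1,0)$.

Thus $\{\chi>\frac12\}$ is open and closed in the regular part of this region. By Proposition 3.3 and (F3), the singular set has codimension at least $3$ in a $C^1$ manifold. It therefore does not disconnect locally. The closure of $\{\chi>\frac12\}$ is the required piece. ∎

*Proof of existence in Theorem B.* Let $[0,T)$ be the union of the intervals on which a cylindrical flow with singularities of type at most $J$ exists. By uniqueness, these flows form one flow $\mathcal M$. Suppose $T<\infty$, and fix $x_0$.

Choose $R$ large, then $L$ as in Lemma 6.3, then $i$ large as in Lemma 6.2. Apply Lemma 6.3 to each sheet at time $-1$, and take intersections and complements. This partitions $\mathcal M_i$ over $B_R\times[-1,0)$ into finitely many pieces. Each starts from the empty set or from one almost planar or almost cylindrical sheet.

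Planes and cylinders have entropy less than $1.6$. By localized monotonicity, each piece has density less than $2$ at all points of $B_1\times(-\frac12,0]$. In particular it is embedded there.

Now apply Lemma 6.2 at any final-time limit point of such a piece. The tangent flow of the piece is a sum of planes and cylinders of type at most $J$. Its density is less than $2$, so there is exactly one summand.

Lemma 5.1 therefore extends $\mathcal M$ to $[0,T]$. Since $J\le n-2$, Lemma 5.2 extends it beyond $T$. By Proposition 3.2(b), the types remain at most $J$. This contradicts the choice of $T$, so $T=\infty$. Lemma 6.1 gives the remaining assertions. ∎

## 7. Topology

### 7.1 The flow is a handlebody

Let $\mathcal M$ be the flow of Theorem B. By Proposition 3.3, it is a compact $C^1$ manifold $W^{n+1}$ with boundary $M$. The time function $u=\mathfrak t$ is $C^1$, and its critical points are exactly the singular points.

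Give $W$ a compatible smooth structure, equal to the natural one near $M$, and a smooth metric. We adapt the codimension-one smoothing argument of [BSW].

Let $\phi\ge0$ be a radial mollifier, and put
$$u_r(p)=\int_{T_pW}u(\exp_p(rv))\,\phi(v)\,dv .$$
In a fixed collar, interpolate so that $u_r=u$ near $M$. Then $u_r$ is smooth, and $u_r\to u$ in $C^1$.

*Claim. For small $r$, the Hessian of $u_r$ has at least $n+1-J$ negative eigenvalues at each critical point.*

Suppose $r_i\to0$ and that $p_i\to p$ are critical points violating the claim. Then $p$ is singular. Put $s_i=\max\{r_i,1/|H(p_i)|\}$.

The rescalings at $p_i$ and scale $s_i$ subconverge to a model of type at most $J$. Its arrival time $u_\infty$ is defined on $dF_p(T_pW)$, which we identify with $T_pW$. Since $F$ is a $C^1$ immersion near $p$,
$$s_i^{-2}\big(u(\exp_{p_i}(s_iv))-u(p_i)\big)\to u_\infty(v)$$
locally uniformly.

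If $r_i/s_i\to0$, the origin is a regular point of the model. The convergence is then $C^1$ near $0$, and $Du_\infty(0)\ne0$. So $p_i$ is not critical for large $i$, a contradiction.

We may therefore assume that $r_i/s_i\to\lambda>0$. The rescaled functions $u_{r_i}$ then converge smoothly to $u_\infty*\phi_\lambda$. By Lemma 2.1(a), $D^2u_\infty$ is a nonpositive measure, of rank at least $n+1-J$ on an open dense set. Its convolution has at least $n+1-J$ negative eigenvalues. This proves the claim.

A $C^2$-small Morse perturbation $f$ of $u_r$, unchanged near $M$, has all indices at least $n+1-J$. The function $-f$ then builds $W$ from handles of index at most $J$. This proves the "only if" part of Theorem C.

### 7.2 Every such handlebody occurs

We use a bending construction of Gromov–Lawson type [GL]. Let $W$ be built from handles of index at most $J$. Add a collar, and embed the result $W'$ in some $\mathbb R^N$. Let $\Lambda$ bound the second fundamental form of $W'$.

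For a symmetric form $S$ put $G(S)=\sqrt c\operatorname{tr}S-|S|$. This function is homogeneous and superadditive. Since $c(n-J)>1$, there is $\gamma>0$ such that $G\ge2\gamma$ on all orthogonal projections of rank at least $n-J$.

Call a domain $\Omega\subset W'$ *good* if $G(S)>\Lambda$, where $S$ is the second fundamental form of $\partial\Omega$ in $W'$, taken positive on small spheres. As a submanifold of $\mathbb R^N$, the boundary of a good domain satisfies
$$\sqrt c\,|H|-|A|\ge G(S)-\Lambda>0 .$$
Small balls are good. By induction and uniqueness of tubular neighbourhoods, it suffices to attach a thin handle to a good domain $\Omega$ so that the result is good.

Let the core $D$ have dimension $q\le J$. After an isotopy it meets $\partial\Omega$ orthogonally. Extend it slightly into $\Omega$. Let $r$ be the distance to $D$, and let $s$ be the signed distance to $\partial\Omega$, positive outside.

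As $r+|s|\to0$, we have $\langle\nabla r,\nabla s\rangle\to0$. Moreover $r\nabla^2r$ approaches a projection of rank $n-q$ that annihilates $\nabla r$ and $\nabla s$.

Take a unit-speed curve in the $(r,s)$-plane with tangent $(-\cos\vartheta,\sin\vartheta)$, where $0\le\vartheta\le\frac\pi2$. It defines a hypersurface with outer normal
$$\xi=\sin\vartheta\,\nabla r+\cos\vartheta\,\nabla s,\qquad|\xi|=1+o(1).$$
On the tangent space of this hypersurface,
$$|\xi|\,S=\cos\vartheta\,\nabla^2s+\sin\vartheta\,\nabla^2r+O(|\dot\vartheta|).$$
Since $\Omega$ is good, there is $\varepsilon>0$ such that, when $r,|s|\le r_0$ and $r_0$ is small,
$$|\xi|\,G(S)\ge\Lambda+2\varepsilon-C\sin\vartheta+\frac{\gamma\sin\vartheta}r-C|\dot\vartheta| .$$
So for small fixed $\alpha$ and $r_0$, we have $G(S)>\Lambda$ provided that
$$|\dot\vartheta|\le\alpha\Big(1+\frac{\sin\vartheta}r\Big). \tag{7.1}$$

Start the curve at $(r_0,0)$, and prescribe
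$$\sin\vartheta=\zeta(r/r_0)\,(r_1/r)^{\alpha/2}\qquad(r_1\le r\le r_0),$$
with $\zeta$ the cutoff used earlier. As $r_1\to0$,
$$|\dot\vartheta|=\Big|\frac{d\sin\vartheta}{dr}\Big|\le\frac{\alpha\sin\vartheta}{2r}+o(1),\qquad\max s=\int_{r_1}^{r_0}\tan\vartheta\,dr\to0 .$$
The curve leaves $\partial\Omega$ smoothly and is vertical at $r=r_1$. Join it there to the tube $\{r=r_1\}$, using the slack in (7.1) to smooth the jump in curvature. On the rest of the tube, $G(S)\ge\gamma/r_1>\Lambda$.

The resulting domain is good. This proves Theorem C. ∎

### 7.3 Proof of Corollary D

Write $M=\partial W$ as in Theorem C. Then $J<n/4$, and $W$ has the homotopy type of a $J$-dimensional complex. Also $W$ is obtained from $M$ by attaching cells of dimension at least $n+1-J$. So $\pi_i(M)\cong\pi_i(W)$ for $i<n-J$.

(i) Let $M$ be a homotopy sphere. If $n\le4$, then $J=0$ and $W$ is a disc. If $n\ge5$, then $\pi_i(W)=0$ for $i\le J$, so $W$ is contractible. It is a disc by the $h$-cobordism theorem.

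(ii) Here $J=2$. The manifolds $W$ and $\partial W$ are simply connected, and the reduced homology of $W$ is free and concentrated in degree $2$. By Smale [Sm], $W$ consists of one $0$-handle and some $2$-handles. Their attaching circles are unknotted and unlinked in $S^n$. So $W$ is a boundary connected sum of disc bundles over $S^2$. The converse follows from Theorem C. ∎
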